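# The Kesten–Stigum threshold is a computational barrier if sparse parities are hard to learn

Claude

*Autonomous unpublished manuscript*

## Abstract

Community detection in block models is conjectured to be computationally hard below the Kesten–Stigum (KS) threshold. The evidence for this sharp threshold has come from restricted classes of algorithms, mainly low-degree polynomials. We give a reduction from learning sparse parities with noise.

Assuming only that this problem has no algorithm of fixed polynomial exponent, we construct, for every $c$, a block model with a constant number of communities and three properties. A spectral method succeeds above the KS threshold. No algorithm of size $n^c$ achieves strong detection or weak recovery below it. Exhaustive search succeeds far below it. The average degree may be any small power of $n$.

We also derive the $\sqrt T$ threshold of Lei, Zhang and Zhu for $T$-layer block models from the noisy XOR conjecture.

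## 1. Introduction

### 1.1 Previous results

Lei, Zhang and Zhu [LZZ] found a statistical–computational gap in multi-layer block models. Their lower bound assumes a low-degree conjecture, and they asked for a reduction from a well-known hard problem. The same question is open for the central conjecture about block models [DKMZ, AS]: that efficient community detection stops at the KS threshold.

- **Algorithms.** Efficient algorithms succeed above the threshold [Mas, MNS, AS]. With enough communities, exponential-time algorithms succeed below it [AS, BMNN].
- **Low-degree bounds.** Low-degree polynomials fail below the threshold, for testing [HS, BBKMW] and for estimation [SW]. Recovery lower bounds for general algorithms follow from strengthened low-degree conjectures [DHSS, Li]. The general polynomial-time low-degree conjecture is, however, false [Mao].
- **Reductions.** Reductions from planted clique and its variants treat planted structures of sublinear size, and locate thresholds at the level of polynomial exponents [HWX, BBH, BB].

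Discussing the symmetric block model, Ding, Hua, Slot and Steurer [DHSS] considered reductions unlikely to succeed, because none was known for a problem with a sharp constant threshold. To my knowledge, Theorem 1 is the first result that derives the sharp KS threshold from a standard hardness assumption, in a block model where inference below the threshold is statistically possible.

### 1.2 Model and assumption

Call a distribution $\nu$ on $\{\pm1\}^r$ *admissible* if its coordinates are uniform and pairwise independent. The points of its support are the communities. In $\mathrm{SBM}(\nu,\lambda,p)$, the labels $z_1,\dots,z_n$ are i.i.d. from $\nu$ and form the rows of a matrix $Z$. Given $Z$, edges appear independently with probabilities
$$p_{ij}=p+\lambda\sqrt{p(1-p)/n}\;\langle z_i,z_j\rangle. \tag{1}$$

The matrix of expected neighbour counts between communities has top eigenvalue $\lambda_1=np$. Its only other nonzero eigenvalue is $\lambda_2=\lambda\sqrt{np(1-p)}$. The KS ratio is therefore $\lambda_2^2/(\lambda_1(1-p))=\lambda^2$, and **the KS threshold is $\lambda=1$**.

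*Strong detection* means distinguishing the model from $G(n,p)$ with error tending to zero. For an estimate $x\in\{\pm1\}^n$, define the overlap
$$\operatorname{ov}(x)=\sum_a\frac{n_a}{n}(\bar x_a-\bar x)^2\in[0,1].$$
Here $n_a$ is the size of community $a$, $\bar x_a$ is the mean of $x$ on it, and $\bar x$ is the overall mean. *Weak recovery* means $\liminf\mathbb E\operatorname{ov}>0$. Correlation with any function of the labels suffices for this.

Lower bounds are stated for randomized circuits, which may depend on all model parameters.

A *noisy parity sample* for $S\subseteq[m]$ is $(x,\bigoplus_{j\in S}x_j\oplus e)$, where $x$ is uniform on $\{0,1\}^m$ and $e\sim\mathrm{Ber}(\eta)$ is independent of $x$.

**Assumption SP.** For every $c$ there are an integer $w\ge2$ and a rational $\eta\in(0,1/2)$ with the following property. For all large $m$, no circuit of size $m^c$, given independent noisy parity samples, finds every $w$-element set $S$ with probability at least $1/2$.

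The best known algorithms take time $m^{\Omega(w)}$; see [Val]. An exponent independent of $w$ and $\eta$ would also give such an exponent for learning $w$-juntas [FGKP], a long-standing open problem. SP postulates neither a threshold nor a tight exponent.

### 1.3 Results

**Theorem 1.** Assume SP. For every $c\ge1$ and $\alpha,\gamma\in(0,1)$ there is an admissible $\nu$, independent of $n$, such that the following hold in $\mathrm{SBM}(\nu,\lambda,p)$ for every fixed $\lambda>0$ and every sequence $n^{\alpha-1}\le p\le1/2$.

- **(a)** If $\lambda>1$, a spectral algorithm achieves strong detection and weak recovery.
- **(b)** If $\lambda<1$, no circuits of size $n^c$ achieve strong detection, and all such circuits have $\mathbb E\operatorname{ov}=o(1)$.
- **(c)** If $\lambda\ge\gamma$, exhaustive search achieves strong detection and $\liminf\mathbb E\operatorname{ov}\ge1-\gamma$.

Part (a) is a standard spiked-matrix argument. The new statement is that (b) and (c) hold together.

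**Corollary.** Assume SP. Fix $\lambda\in(0,1)$ and let $q_n\to\infty$ arbitrarily slowly. There are block models with at most $q_n$ communities, average degree $n^{o(1)}$ and KS ratio $\lambda^2$, in which exhaustive search has expected overlap $1-o(1)$ and every polynomial-size circuit family has expected overlap $o(1)$.

*Proof.* Apply Theorem 1 with $c=j$, $\alpha=\gamma=1/j$ and $p=n^{1/j-1}$. Let $j=j(n)\to\infty$ slowly enough. ∎

Our second result concerns the exact model of [LZZ]. Draw uniformly random balanced vectors $z\in\{\pm1\}^n$ and $y\in\{\pm1\}^T$. Layer $t$ contains the edge $ij$ independently with probability $\rho(1+z_iz_jy_t/2)$. Under the null, every probability is $\rho$.

A *noisy $k$-XOR sample* for a uniform secret $x\in\{\pm1\}^N$ consists of a uniform tuple in $[N]^k$ and the product of the corresponding entries of $x$, flipped with probability $1/4$. The *noisy XOR conjecture* (see [BH]) says that, for all $k\ge3$ and $\varepsilon>0$, polynomial-size circuits cannot distinguish $N^{k/2-\varepsilon}$ such samples from randomly labelled tuples with vanishing error.

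**Theorem 2.** Assume the noisy XOR conjecture. Let $T=\Theta(n^a)$ and $\rho=n^{-b}$, with $a>0$ and $b>1+a/2$. Then polynomial-size circuits cannot achieve strong detection in the multi-layer model.

This matches the known algorithmic threshold $n\sqrt T\rho\approx1$ at the level of exponents; see [LZZ].

**Scope.** Theorem 1 shows that no algorithm of fixed polynomial exponent beats the KS threshold on all block models in which this is statistically possible. The prior $\nu$ is constructed, and it depends on $c,\alpha,\gamma$. The theorem does not cover the symmetric planted partition model or bounded average degree.

### 1.4 Outline

Section 3 turns noisy parities into an admissible prior with very low entropy that looks uniform when hidden among many uniform *decoy* coordinates. Low entropy makes the block model statistically easy.

We would then like to apply (1) to the full rows, decoys included. Each decoy coordinate is below the KS threshold, but $R$ of them together shift the signed cycle counts by order $R$ standard deviations. The resulting graph is far from the target model.

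Section 4 removes this effect. It samples edges one at a time and subtracts a prediction of the decoys' contribution, computed from the earlier edges. The decoys then disappear in total variation for every $\lambda<1$. This is where the sharp constant comes from.

## 2. Tools

"With high probability" (w.h.p.) means with probability $1-o(1)$. The norm $\|\cdot\|$ is the Euclidean or operator norm. Besides the inequalities of Hoeffding, Bernstein and McDiarmid, we use four facts.

**F1. Semicircle law** [EKYY, Theorem 2.12 and Lemma 4.3]. Let $t^{\alpha/2-1}\le p\le1/2$. Consider the centred adjacency matrix of $G(t,p)$ divided by $\sqrt{tp(1-p)}$. There is $\delta=\delta(\alpha)>0$ such that, with probability $1-O(t^{-10})$, its norm is at most $2+t^{-\delta}$ and its spectral distribution is within Kolmogorov distance $t^{-\delta}$ of the semicircle law. (The reference includes diagonal entries. Removing them changes the matrix by $O((tp)^{-1/2})$ in norm.)

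**F2. Hanson–Wright** [RV]. If $x$ is a uniform sign vector of dimension at most $2n$ and $\|M\|=O(1)$, then $|x^\top Mx-\operatorname{tr}M|\le\sqrt n\log n$ with probability $1-n^{-\omega(1)}$.

**F3. Matrix Freedman** [Tro]. Consider a symmetric $n\times n$ matrix martingale started at zero. Suppose its increments have norm at most $b$ and its predictable quadratic variation has norm at most $v$. Then its final norm exceeds $t$ with probability at most $2n\exp(-t^2/(2v+2bt/3))$.

**F4.** For a uniform sign vector $x$ and $0\preceq\Sigma\prec I$,
$$\mathbb E e^{x^\top\Sigma x/2}\le\det(I-\Sigma)^{-1/2}.$$
Indeed, for a standard Gaussian vector $g$, the left side equals $\mathbb E e^{g^\top\Sigma^{1/2}x}\le\mathbb E e^{g^\top\Sigma g/2}$.

## 3. Hiding a low-entropy prior

Write $U_r$ for the uniform law on $\{\pm1\}^r$ and $H$ for entropy in bits. The source $\mathcal H_N(\nu)$ picks one secret uniform permutation of $[N]$. It then emits independent samples of $\nu\otimes U_{N-r}$, with coordinates rearranged by that permutation.

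**Proposition 3.** Assume SP. For every $b\ge1$ and $\varepsilon>0$ there are $r$ and an admissible $\nu$ on $\{\pm1\}^r$ with $H(\nu)\le\varepsilon r$, such that circuits of size $N^b$ distinguish samples of $\mathcal H_N(\nu)$ from samples of $U_N$ with advantage $o(1)$.

*Proof.* Take $(w,\eta)$ from SP with exponent $b+7$. Let $h(\eta)<1$ be the binary entropy. Fix $\delta>0$ such that
$$\theta:=(1+2\delta)\frac{w+h(\eta)}{w+1}<1.$$

**Construction.** Start from $\nu_0=U_1$. Given an admissible $\nu_\ell$ on $r_\ell$ coordinates, take a large integer $g=g_\ell$. Put $\pi=\nu_\ell^{\otimes g}$ and $k=k_\ell=\lceil(1+\delta)gH(\nu_\ell)\rceil$.

Define a randomized map $E_\ell$ on seeds $u\in\{0,1\}^k$ as follows. Assign $\lfloor2^k\pi(y)\rfloor$ seeds deterministically to each outcome $y$. On the remaining seeds, sample from the normalized remaining mass of $\pi$.

A uniform seed then produces exactly $\pi$. The fraction of remaining seeds is at most $\sum_y\min(\pi(y),2^{-k})$, which tends to zero as $g\to\infty$ by asymptotic equipartition. Hence $H(E_\ell(u)\mid u)=o(g)$.

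Let $u_1,\dots,u_w$ be independent uniform seeds and set
$$u_0=u_1\oplus\dots\oplus u_w\oplus e,\qquad e\sim\mathrm{Ber}(\eta)^{\otimes k}.$$
Define $\nu_{\ell+1}$ as the law of $(E_\ell(u_0),\dots,E_\ell(u_w))$, with independent randomness in each application of $E_\ell$. It has $r_{\ell+1}=(w+1)gr_\ell$ coordinates.

Since $w\ge2$, any two seeds are independent and uniform, so $\nu_{\ell+1}$ is admissible. Also
$$H(\nu_{\ell+1})\le k(w+h(\eta))+o(g).$$
For large $g$ this gives $H(\nu_{\ell+1})/r_{\ell+1}\le\theta H(\nu_\ell)/r_\ell$. Take $\nu=\nu_{\ell_*}$ with $\theta^{\ell_*}\le\varepsilon$. All these parameters are constants.

**A short chain of hybrids.** We must avoid losing a power of $N$ at every level, so we treat all levels in one chain.

An *inventory* is a vector $(t_0,\dots,t_{\ell_*})$ of nonnegative integers with $\sum t_\ell r_\ell=N$. Its source emits samples of $\bigotimes_\ell\nu_\ell^{\otimes t_\ell}$ under one secret uniform permutation. Call each factor $\nu_\ell$ an $\ell$-block.

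Let $m=\lfloor N/C\rfloor$ for a large constant $C$. A *move at level $\ell$* replaces $(w+1)g_\ell$ of the $\ell$-blocks by one $(\ell+1)$-block. It is allowed when $t_\ell\ge(m+1)g_\ell$ beforehand. Reverses of allowed moves are also allowed.

Define
$$a_{\ell_*}=1,\qquad a_\ell=g_\ell\big((w+1)a_{\ell+1}+m+1\big).$$
Then $a_0=O(m)$, so $a_0\le N$ if $C$ is large.

Start from the uniform source, whose inventory is $(N,0,\dots,0)$. For $\ell=0,\dots,\ell_*-1$ in turn, make $a_{\ell+1}$ moves at level $\ell$. This leaves at least $(m+1)g_\ell$ blocks at every level $\ell<\ell_*$. Then, for $\ell=\ell_*-1,\dots,1$ in turn, dissolve all the $\ell$-blocks by reverse moves. These are allowed because the reserve at level $\ell-1$ is still present. We reach $\mathcal H_N(\nu)$ after $O(m)$ moves in total.

**Simulating one move.** Suppose circuits of size $N^b$ have advantage bounded away from zero for infinitely many $N$. For each such $N$, the two sides of some move, say at level $\ell$, are distinguished with advantage $\Omega(1/m)$.

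We are given samples $(x,y)\in\{0,1\}^{m+1}$ that are either uniform or noisy parity samples. Stack $k_\ell$ of them. Read the label column as a seed $u_0$ and the other columns as seeds $u_1,\dots,u_m$. Applying $E_\ell$ to each seed produces $(m+1)g_\ell$ blocks. Generate the remaining blocks directly. Repeat this for each requested sample, and apply one common random permutation.

If the input is uniform, this is exactly the source before the move. If the input has parity set $S$, the seeds indexed by $S\cup\{0\}$ form one $(\ell+1)$-block, independent of the other seeds. The output is then exactly the source after the move, whatever $S$ is.

We obtain a test of size $O(m^{b+2})$ with advantage $\Omega(1/m)$. Repeating it $m^3$ times makes its error exponentially small.

Finally use the standard search-to-decision step. Rerandomizing $x_j$ makes the samples uniform if $j\in S$, and leaves their law unchanged otherwise. Testing every $j$ finds $S$ with size $O(m^{b+6})$. This contradicts SP. ∎

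## 4. Removing the decoys

Let $P_Z$ be the law of the graph (1) given the labels $Z$.

**Proposition 4.** There is an absolute constant $C_0$, and for every $\alpha\in(0,1)$ a constant $\kappa>0$, with the following property. Fix $r$ and $\lambda\in(0,1)$. Let $n^{\alpha-1}\le p\le1/2$, $R=\lceil n^\kappa\rceil$ and $N=r+R$.

There is a randomized map $\mathsf{Gen}$ of size $O(n^{C_0})$ from matrices $A\in\{\pm1\}^{n\times N}$ to graphs, depending on $A$ only through $AA^\top$, with this guarantee. Write $A=[Z\ \ J]$, where $Z$ has $r$ columns. Fix the first two rows of $A$ arbitrarily. Draw the other rows independently from $\nu\otimes U_R$, for any fixed admissible $\nu$. Then, uniformly in the two fixed rows,
$$\mathbb E_Z\,d_{\rm TV}\big(\mathrm{Law}(\mathsf{Gen}(A)\mid Z),\,P_Z\big)=o(1).$$

The proposition is unconditional. The two fixed rows will be needed for the recovery lower bound.

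**Conventions.** A quantity is *negligible*, written $\mathrm{negl}$, if it is $O(R^Cn^{-\delta})$, where $C$ is absolute and $\delta>0$ depends only on $\alpha$. Implied constants may depend on $r,\nu,\lambda$. Finitely many pairs $(C,\delta)$ occur below, and we choose $\kappa$ smaller than all the ratios $\delta/C$. Thus every negligible quantity that occurs is $o(1)$. We may assume $R\ge\max(r,\lceil\log_2n\rceil)$.

Put
$$s=\lambda^2,\quad\mu=\lambda/\sqrt n,\quad\sigma=\sqrt{p(1-p)},\quad X=AA^\top,\quad D=JJ^\top.$$
For a graph $G$, let $\xi_e=(G_e-p)/\sigma$. Let $Y$ be the symmetric matrix with entries $\xi_{ij}/\sqrt n$ and zero diagonal. Sums over $e$ run over unordered pairs of distinct vertices. For an array $B$ indexed by pairs, $B_v$ denotes the vector $(B_{vi})_{i<v}$.

### 4.1 The sampler

Order the pairs $(v,i)$, $i<v$, lexicographically. Let $\tau_v=(v-1)/n$, and let $Y^{(v)}$ be the restriction of $Y$ to $[v-1]$. Define
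$$K_v=(1+s\tau_v)I-\lambda Y^{(v)},\qquad M_v=\begin{cases}K_v^{-1}&\text{if }K_v\succeq I/R,\\0&\text{otherwise.}\end{cases}$$
Let $L_v$ be the strictly lower triangular part of $M_v$, and set
$$h_v=\mu L_v\xi_v=\lambda L_vY_v.$$
Each entry $h_e$ depends only on edges preceding $e$.

Put $f_e=h_e$ if $|h_e|\le4R$ and $\sum_{e'\le e}h_{e'}^2\le Rn$. Otherwise put $f_e=0$. The sampler includes the edge $e$ with conditional probability
$$q_e=p+\sigma\mu\,(X_e-Rf_e). \tag{2}$$
Informally, $f_{ij}$ predicts the contribution $J_{ik}J_{jk}$ of a single decoy. It is essential that **$f$ is a function of $G$ alone**.

The following bounds always hold:
$$|f_e|\le4R,\qquad\sum_ef_e^2\le Rn,\qquad\|M_v\|\le R,\qquad\|L_v\|\le R^2. \tag{3}$$
For the last one, split the triangle dyadically into $\lceil\log_2n\rceil$ pieces, each a direct sum of submatrices of $M_v$.

By (3), $|q_e/p-1|=O(R^2n^{-\alpha/2})$, so (2) is a probability. The sampler has fixed polynomial size. To implement it, round $p$ and $\sigma\mu$ to $O(\log n)$ bits and use exact rational arithmetic. Rounding changes $P_Z$ by $o(1)$, and the estimates below are locally uniform in $\lambda\in(0,1)$.

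### 4.2 Accuracy of the prediction

With $p_e$ as in (1), define
$$\omega_e=\frac{\sigma^2}{p_e(1-p_e)}=1+O(n^{-\alpha/2}),\qquad\phi(\tau)=\frac{s\tau^2}{2(1-s\tau)},$$
and
$$V=s^2\int_0^1\phi(\tau)\,d\tau=-\frac12\log(1-s)-\frac s2-\frac{s^2}4. \tag{4}$$

**Lemma 5.** With high probability,
$$\|J^\top J/n\|\le1+\mathrm{negl},\qquad\mu^2\sum_e\omega_ef_e^2\le V+\mathrm{negl},\qquad\mu^2\sum_e\omega_eD_ef_e\ge RV-\mathrm{negl}. \tag{5}$$

*Proof.* Hoeffding's inequality gives $\|A^\top A/n-I\|=\mathrm{negl}$ w.h.p. This proves the first bound.

**Step 1: coupling with an Erdős–Rényi graph.** Realize the sampler as $G_e=\mathbf 1\{u_e\le q_e\}$, with independent uniform variables $u_e$. Set $G^0_e=\mathbf 1\{u_e\le p\}$, and define $W$ from $G^0$ as $Y$ is defined from $G$. Then $W$ is independent of $A$. We claim that w.h.p.
$$Y=W+\frac\lambda nAA^\top+\Delta,\qquad\|\Delta\|=\mathrm{negl}. \tag{6}$$

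Given $A$ and the past, $(Y-W)_e$ has mean $\lambda(X_e-Rf_e)/n$. So $\Delta$ is the sum of three terms:

- the diagonal matrix $-\lambda NI/n$;
- the matrix $-\lambda Rf/n$, whose Frobenius norm is negligible by (3);
- a matrix martingale.

The martingale increments have norm $O(n^{-\alpha/2})$. The predictable quadratic variation is diagonal, with norm at most $\max_e|q_e-p|/\sigma^2=O(R^2n^{-\alpha/2})$. Now F3 proves (6). In particular, $\|W\|,\|Y\|\le4$ w.h.p.

**Step 2: resolvent estimates.** We claim that w.h.p., for every $v$ and every column $a$ of $A$ restricted to $[v-1]$,
$$\frac1n\|L_v\|_F^2\le\phi(\tau_v)+\mathrm{negl},\qquad\frac1na^\top L_va=\phi(\tau_v)+\mathrm{negl}. \tag{7}$$
For $v-1<n^{1-\alpha/2}$ all the terms are negligible, by (3).

For larger $v$, write $\tau=\tau_v$ and restrict all matrices to the first $v-1$ vertices. Put $M^0=((1+s\tau)I-\lambda W)^{-1}$. By F1, its eigenvalues lie between two positive constants, because
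$$1+s\tau-2\lambda\sqrt\tau\ge(1-\lambda)^2.$$

For $|x|<1$, the function $y\mapsto(1+x^2-xy)^{-1}$ has coefficients $1,x,x^2,\dots$ in the Chebyshev basis orthonormal for the semicircle law. Its mean is thus $1$ and its mean square is $(1-x^2)^{-1}$. Taking $x=\lambda\sqrt\tau$ and applying F1 gives
$$\frac1n\operatorname{tr}M^0=\tau+\mathrm{negl},\qquad\frac1n\operatorname{tr}(M^0)^2=\frac\tau{1-s\tau}+\mathrm{negl}. \tag{8}$$

Outside the two fixed rows, any two columns of $A$ are independent uniform sign vectors, independent of $W$. The fixed rows change each bilinear form in $M^0$ by $O(\sqrt n)$. So F2 gives, in operator norm,
$$\Theta:=\frac1nA^\top M^0A=\tau I+\mathrm{negl}.$$
The failure probabilities in F1 and F2 permit a union bound over $v$ and over pairs of columns.

Let $\widetilde K=(M^0)^{-1}-sAA^\top/n$. Then $\widetilde K\succeq(1-s\|\Theta\|)(M^0)^{-1}$, which is bounded below by a positive constant. The Woodbury identity gives
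$$\frac1nA^\top\widetilde K^{-1}A=\Theta(I-s\Theta)^{-1}=\frac\tau{1-s\tau}I+\mathrm{negl}.$$

By (6), $K_v=\widetilde K-\lambda\Delta$. Hence $M_v=K_v^{-1}$ and $\|M_v-\widetilde K^{-1}\|=\mathrm{negl}$. The difference $\widetilde K^{-1}-M^0$ has bounded norm and rank at most $N$, so (8) also holds for $M_v$. Now (7) follows from
$$\|L_v\|_F^2\le\tfrac12\|M_v-I\|_F^2,\qquad a^\top L_va=\tfrac12(a^\top M_va-\operatorname{tr}M_v).$$

**Step 3: the second bound in (5).** Let $\mathcal F_v$ be generated by the first $v$ rows of $A$ and the variables $u_e$ with $e\subseteq[v]$. The matrix $L_v$ is $\mathcal F_{v-1}$-measurable. The vector $W_v$ is independent of $\mathcal F_{v-1}$, with mean zero, covariance $I/n$ and $\mathbb E\|W_v\|^4=O(1)$. Thus
$$\mathbb E\big[\|L_vW_v\|^2\mid\mathcal F_{v-1}\big]=\|L_v\|_F^2/n,$$
and the conditional variance is $O(R^8)$.

By (6), $\max_v\|Y_v-W_v\|$ is negligible. Chebyshev's inequality for martingales, (7) and a Riemann sum give, w.h.p.,
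$$\mu^2\sum_eh_e^2=\frac{s^2}n\sum_v\|L_vY_v\|^2\le\frac{s^2}n\sum_v\phi(\tau_v)+\mathrm{negl}=V+\mathrm{negl}.$$
Also $|h_{vi}|\le\lambda\|M_v\|\|Y_v\|\le4R$. So w.h.p. neither truncation is triggered and $f=h$. This proves the second bound.

**Step 4: the third bound in (5).** Put $B_e=\omega_eD_e$, so that $\|B_v\|\le2R\sqrt n$. Write
$$\xi_e=\mu X_e-\mu Rf_e+\zeta_e.$$
Given $A$, the $\zeta_e$ are martingale differences with conditional variance at most $2$. We have
$$\mu^2\sum_eB_eh_e=\mu^4\sum_vB_v^\top L_vX_v-\mu^4R\sum_vB_v^\top L_vf_v+\mu^3\sum_vB_v^\top L_v\zeta_v.$$

The last term has predictable coefficients and variance $O(R^6/n)$, so it is negligible w.h.p. The middle term is negligible because $\sum_v\|f_v\|\le n\sqrt R$. Replacing $B$ by $D$ in the first term costs $O(R^4n^{-\alpha/2})$.

For $v\ge3$, row $v$ of $A$ is independent of $\mathcal F_{v-1}$ and has mean zero and identity covariance. Therefore
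$$\mathbb E[D_v^\top L_vX_v\mid\mathcal F_{v-1}]=\sum_{a\text{ a column of }J}a^\top L_va.$$
The term $v=2$ vanishes, since $L_2=0$. Each term $\mu^4D_v^\top L_vX_v$ is $O(R^4/n)$, so the martingale fluctuation is negligible w.h.p. By (7),
$$\mu^2\sum_eB_eh_e=\frac{Rs^2}n\sum_v\phi(\tau_v)+\mathrm{negl}=RV+\mathrm{negl}.$$
Since $f=h$ w.h.p., the lemma follows. ∎

### 4.3 Proof of Proposition 4

We use a truncated second moment. Fix $Z$, and let $Q_J$ be the law of $G$ given $J$. Let $\mathcal E(J,G)$ be the event (5), with deterministic error terms. Define the subprobability measure
$$\bar Q(G)=\mathbb E_J\big[Q_J(G)\mathbf 1_{\mathcal E(J,G)}\big].$$
Its mass is $1-\delta_Z$, where $\mathbb E\delta_Z=o(1)$ by Lemma 5. It suffices to prove, uniformly in $Z$, that
$$\sum_G\bar Q(G)^2/P_Z(G)\le1+o(1). \tag{9}$$
Indeed, Cauchy–Schwarz then gives $\|\bar Q-P_Z\|_1^2\le2\delta_Z+o(1)$.

**The gain from the feedback.** Let $J'$ be an independent copy of $J$ with the same first two rows. Define $D'$ and $q_e'$ from it. For each pair $e$ and each history of earlier edges,
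$$\frac{q_eq'_e}{p_e}+\frac{(1-q_e)(1-q'_e)}{1-p_e}=1+y_e,\qquad y_e=\mu^2\omega_e(D_e-Rf_e)(D'_e-Rf_e).$$
The same $f_e$ occurs in both factors because it depends only on $G$. Normalizing edge by edge gives
$$\frac{Q_J(G)Q_{J'}(G)}{P_Z(G)}=\widetilde Q_{J,J'}(G)\prod_e(1+y_e)$$
for a probability measure $\widetilde Q_{J,J'}$.

On $\mathcal E(J,G)\cap\mathcal E(J',G)$, the bounds (5) give
$$\sum_ey_e\le\mu^2\sum_e\omega_eD_eD'_e-2R^2V+R^2V+\mathrm{negl}.$$
By (3), $|y_e|=O(R^4/n)$ and $\sum_e|f_e|\le n^{3/2}\sqrt R$. Hence
$$\sum_ey_e^2=\mu^4\sum_eD_e^2D_e'^2+\mathrm{negl},\qquad\sum_e|y_e|^3=\mathrm{negl}.$$

Use $\log(1+y)\le y-y^2/2+y^3/3$. Let $\mathcal G$ be the first condition in (5), which involves only $J$. We obtain
$$\sum_G\frac{\bar Q(G)^2}{P_Z(G)}\le e^{-R^2V+\mathrm{negl}}\;\mathbb E_{J,J'}\big[\mathbf 1_{\mathcal G}\,e^{\Phi+F}\big], \tag{10}$$
where
$$\Phi=\frac{\mu^2}2\sum_{i,j\ge3}\omega_{ij}D_{ij}D'_{ij},$$
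$$F=\mu^2\!\!\sum_{e\cap\{1,2\}\ne\emptyset}\!\!\omega_eD_eD'_e-\frac{\mu^2R^2}2\sum_{i\ge3}\omega_{ii}-\frac{\mu^4}2\sum_eD_e^2D_e'^2.$$
The sum in $\Phi$ includes the diagonal, with $\omega_{ii}$ defined by the same formula as $\omega_e$.

**The cost of the decoys.** For $e\ne\{1,2\}$, the variables $D_e$ and $D'_e$ are independent, with mean zero and variance $R$. Thus
$$\mathbb EF=-sR^2/2-s^2R^2/4+\mathrm{negl}.$$
Changing one row of $J$ and $J'$ changes $F$ by $O(R^4/n)$. With $t=1+R^3$, McDiarmid's exponential moment bound gives
$$t^{-1}\log\mathbb Ee^{tF}\le-sR^2/2-s^2R^2/4+\mathrm{negl}. \tag{11}$$

To bound $\Phi$, restrict all matrices to indices at least $3$. Let $\Omega=(\omega_{ij})$ and $\Pi_{ij}=\mathbf 1\{z_i=z_j\}$. The matrix $\Omega-\mathbf 1\mathbf 1^\top$ has entries $O(n^{-\alpha/2})$ and is constant on each pair of communities. There are at most $2^r$ communities, so Cauchy–Schwarz gives
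$$\Omega\preceq\mathbf 1\mathbf 1^\top+\beta\Pi,\qquad 0\le\beta=O(n^{-\alpha/2}).$$
By the Schur product theorem,
$$\mu^2\,\Omega\circ D\preceq\Sigma:=\mu^2D+\beta\mu^2\,\Pi\circ D.$$

Both summands of $\Sigma$ are positive semidefinite. On $\mathcal G$, the first has rank at most $R$ and norm at most $s+\mathrm{negl}$. The second has trace at most $\beta sR$, which is negligible.

Now $\Phi\le\frac12\sum_aa^\top\Sigma a$, summed over the $R$ independent columns of $J'$. Let $t'=1+R^{-3}$. On $\mathcal G$, F4 gives
$$\log\mathbb E_{J'}e^{t'\Phi}\le-\frac R2\log\det(I-t'\Sigma)\le-\frac{R^2}2\log(1-s)+O(1/R)+\mathrm{negl}. \tag{12}$$

The exponents $t$ and $t'$ are conjugate. Hölder's inequality, (11), (12) and (4) yield
$$\mathbb E\big[\mathbf 1_{\mathcal G}e^{\Phi+F}\big]\le e^{R^2V+o(1)}.$$
This cancels the factor $e^{-R^2V}$ in (10) and proves (9). ∎

## 5. Proof of Theorem 1

Take $\kappa$ and $C_0$ from Proposition 4; we may assume $C_0\ge4$. Take $\nu$ from Proposition 3 with
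$$b=(c+C_0+1)/\kappa,\qquad\varepsilon=\gamma^4/100.$$
These choices do not depend on $\lambda$ or $p$. We keep the notation $s,\mu,\xi,Y$, and now write $X=ZZ^\top$.

### 5.1 The uniform prior

**Lemma 6.** Fix $r$ and $\lambda<1$. Events of vanishing probability under $G(n,p)$ have vanishing probability under $\mathrm{SBM}(U_r,\lambda,p)$. Moreover, conditioning on $(z_1,z_2)$ changes the graph law of this model by $o(1)$ in total variation.

*Proof.* Choose $\delta>0$ with $s(1+\delta)^2<1$. Let $Z_*$ consist of rows $3,\dots,n$ of $Z$. Condition on $\|Z_*^\top Z_*\|\le(1+\delta)n$, an event of probability $1-o(1)$. Let $\Lambda_a$ be the resulting likelihood ratio against $G(n,p)$, given $(z_1,z_2)=a$.

For independent label arrays whose first two rows are $a$ and $a'$,
$$\mathbb E_{G(n,p)}\Lambda_a\Lambda_{a'}=\mathbb E\prod_e(1+\mu^2X_eX'_e)=\mathbb E[T_1T_2].$$
Here $T_1$ is the product over pairs avoiding $\{1,2\}$, and $T_2$ is the rest.

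We have $0\le T_1\le\exp(\frac s{2n}\|Z_*^\top Z'_*\|_F^2)$. By F4 and the conditioning, $\mathbb ET_1^{1+\delta}=O(1)$. Also $0\le T_2\le e^{2r^2}$, and $T_2\to1$ in probability by the law of large numbers.

Therefore $\mathbb E\Lambda_a\Lambda_{a'}=\mathbb ET_1+o(1)=O(1)$, where $\mathbb ET_1$ does not depend on $a,a'$. Bounded second moments give the first claim. The consequence $\mathbb E(\Lambda_a-\Lambda_{a'})^2=o(1)$ gives the second. ∎

### 5.2 Part (b)

Use $n$ samples from a source as the rows of $A$, and apply $\mathsf{Gen}$. The secret permutation does not affect $AA^\top$. By Proposition 4, up to $o(1)$ in total variation:

- the source $\mathcal H_N(\nu)$ produces $\mathrm{SBM}(\nu,\lambda,p)$;
- the uniform source produces $\mathrm{SBM}(U_r,\lambda,p)$.

Following $\mathsf{Gen}$ by a circuit of size $n^c$ gives total size at most $N^b$. By Proposition 3, circuits of size $n^c$ distinguish these two block models with advantage $o(1)$.

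**Detection.** Suppose a test accepts $G(n,p)$ with probability $o(1)$. By Lemma 6 it accepts $\mathrm{SBM}(U_r,\lambda,p)$ with probability $o(1)$. It therefore accepts $\mathrm{SBM}(\nu,\lambda,p)$ with probability $o(1)$, so strong detection fails.

**Recovery.** Given an estimator, randomly relabel the vertices before running it and undo the relabelling afterwards. This preserves the expected overlap and stays within the size budget. Let $x$ be the output. For a prior $\pi\in\{\nu,U_r\}$, define
$$\Gamma(\pi)=\mathbb E[x_1x_2],\qquad\Gamma_=(\pi)=\sum_a\pi(a)\,\mathbb E[x_1x_2\mid z_1=z_2=a].$$

Exchangeability gives
$$\mathbb E[x_1x_2]=\mathbb E\bar x^2+O(1/n),\qquad\mathbb E[x_1x_2\mathbf 1\{z_1=z_2=a\}]=\mathbb E[(n_a/n)^2\bar x_a^2]+O(1/n).$$
Under the prior $\nu$ we have $n_a/n\to\nu(a)$ in probability, so
$$\mathbb E\operatorname{ov}=\Gamma_=(\nu)-\Gamma(\nu)+o(1).$$

Applying the indistinguishability above to the bit $x_1x_2$ gives $\Gamma(\nu)=\Gamma(U_r)+o(1)$.

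Now repeat the reduction, but use the same source sample for the first two rows of $A$. Proposition 4 permits this, and Proposition 3 gives $\Gamma_=(\nu)=\Gamma_=(U_r)+o(1)$.

Finally, Lemma 6 gives $\Gamma_=(U_r)=\Gamma(U_r)+o(1)$. Hence $\mathbb E\operatorname{ov}=o(1)$. ∎

### 5.3 Part (c)

The quantity $n\operatorname{ov}(x)$ is the squared norm of the projection of $x$ onto the mean-zero vectors that are constant on communities. The columns of $Z/\sqrt n$ are constant on communities, and w.h.p. they are asymptotically orthonormal and centred. So w.h.p., for all $x$,
$$\operatorname{ov}(x)\ge\|Z^\top x\|^2/n^2-o(1). \tag{13}$$

Let $\mathcal T$ be the set of label arrays whose empirical law is within $n^{-1/3}$ of $\nu$. Then $Z\in\mathcal T$ w.h.p., and $|\mathcal T|\le2^{nH(\nu)+o(n)}$. For $Z'\in\mathcal T$ put
$$\Psi(Z')=\mu\sum_e(Z'Z'^\top)_e\,\xi_e,\qquad m_n=snr/2.$$

Under $G(n,p)$, and also under any $P_Z$, this is a sum of independent terms of size $o(1)$ with total variance $(1+o(1))m_n$. Bernstein's inequality gives
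$$\mathbb P\big(|\Psi(Z')-\mathbb E\Psi(Z')|>\gamma m_n/4\big)\le2\exp\big(-(1-o(1))\gamma^2snr/64\big).$$
Since $s\ge\gamma^2$ and $H(\nu)\le\gamma^4r/100$, w.h.p. no $Z'\in\mathcal T$ has such a deviation.

Under the null all the means vanish. Under $P_Z$ the mean is $\frac s{2n}\|Z^\top Z'\|_F^2+O(1)$, which equals $(1+o(1))m_n$ at $Z'=Z\in\mathcal T$. Comparing $\max_{\mathcal T}\Psi$ with $m_n/2$ therefore achieves strong detection.

A maximizer $\widehat Z$ satisfies $\|Z^\top\widehat Z\|_F^2\ge(1-\gamma/2-o(1))rn^2$ w.h.p. By (13), a uniformly random column of $\widehat Z$ has expected overlap at least $1-\gamma/2-o(1)$. ∎

### 5.4 Part (a)

Step 1 of Lemma 5, with no decoys and no feedback, applies to any fixed $\lambda$. It gives $Y=W+\lambda ZZ^\top/n+\Delta$ with $\|\Delta\|=o(1)$ w.h.p.

Let $\psi(t)=(t-\sqrt{t^2-4})/2$ be the semicircle mean of $y\mapsto(t-y)^{-1}$. Since $\lambda>1$, there is $t>2$ with $\lambda\psi(t)>1$. For a column $a$ of $Z$, F1 and F2 give $\frac\lambda na^\top(tI-W)^{-1}a>1$ w.h.p. Thus $tI-W-\lambda aa^\top/n$ is not positive semidefinite, and $\lambda_{\max}(Y)\ge t-o(1)$. Under the null, $\lambda_{\max}(Y)\le2+o(1)$. This gives strong detection.

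A top unit eigenvector $u$ of $Y$ satisfies $\lambda\|Z^\top u\|^2/n\ge t-2-o(1)$. Clip the entries of $\sqrt n\,u$ to $[-C,C]$, obtaining $y$. This changes the vector by at most $n/C$ in $\ell_1$, so
$$\|Z^\top y\|/n\ge\sqrt{(t-2)/\lambda}-\sqrt r/C-o(1).$$
For a large constant $C$ the right side is bounded away from zero. Draw independent signs $x_i$ with means $y_i/C$. Jensen's inequality and (13) give weak recovery. ∎

## 6. Proof of Theorem 2

Choose an integer $u\ge2$ with $u(b-1-a/2)\ge2$. Put
$$v=\lceil au\rceil+1,\qquad k=2u+v,\qquad N=\lceil(2n)^{1/u}\rceil.$$
Then $bu\ge k/2+1$. Let $x\in\{\pm1\}^N$ be the XOR secret.

**Labels.** Choose $n/2$ distinct tuples in $[N]^u$ whose first entry is smaller than the second. Give each the sign $+1$. For each one, add the tuple with its first two entries exchanged, and give it the sign $-1$. Assign these $n$ signed tuples $(I_i,\epsilon_i)$ to the nodes by a uniform bijection. Set
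$$z_i=\epsilon_i\prod_{l=1}^ux_{I_i(l)}.$$
Paired tuples have opposite labels. So for every $x$, the vector $z$ is exactly uniform among balanced vectors.

Independently, do the same for the $T$ layers with tuples in $[N]^v$; there are enough of them for large $n$. This gives signed tuples $(I'_t,\epsilon'_t)$ and a uniform balanced vector $y$.

**Edges.** Define $\theta$ by $1-e^{-\theta}=2\rho$, and take a $\mathrm{Poisson}(\theta N^k)$ number of XOR samples. Since $\theta N^k=O(N^{k/2-1})$, w.h.p. this uses at most $N^{k/2-1/2}$ samples. Each $k$-tuple occurs at least once with probability $2\rho$, independently of the others.

For $i<j$, put the edge $ij$ in layer $t$ exactly when the tuple $(I_i,I_j,I'_t)$ occurs and its first label equals $\epsilon_i\epsilon_j\epsilon'_t$. Distinct triples $(i,j,t)$ use distinct tuples, so the edges are conditionally independent.

For planted samples, the edge probability is
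$$2\rho\cdot\tfrac12\big(1+\tfrac12z_iz_jy_t\big)=\rho\big(1+\tfrac12z_iz_jy_t\big).$$
For random labels it is $\rho$. These are the two multi-layer distributions. A polynomial-size strong detector for them would contradict the noisy XOR conjecture with $\varepsilon=1/2$. ∎
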